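# Efficient Bayesian Inference for Optimal Transport Couplings under Minimal Smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** In many applications of optimal transport the target of inference is the coupling, which records where mass goes. Root-$n$ theory for the coupling is well developed under entropic regularization. For the unregularized coupling between two unknown densities, it has not been known how much smoothness such a theory requires. We answer this question for $s$-Hölder densities that are bounded away from zero on the torus of dimension $d\ge3$. Starting from a nonparametric posterior, we correct each draw by an influence function term and a truncated series of higher-order terms. The corrected posterior of the whole coupling satisfies an efficient Bernstein–von Mises theorem whenever
$$s>s^*(d):=\max\Big\{\frac d4-1,\ \frac{\sqrt{d-1}-1}{2}\Big\}.$$
Below this threshold, root-$n$ estimation is impossible. More precisely, for every smooth test function satisfying an explicit nondegeneracy condition, the minimax rate for its average under the coupling is $n^{-\kappa+o(1)}$, where
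$$\kappa=\min\Big\{\frac12,\ \frac{4s+2}{4s+d},\ \frac{(1+s)(1+2s)}{2s+d}\Big\}.$$

## 1 Introduction

Optimal transport is often used to reconstruct a joint distribution that cannot be observed. In single-cell biology it links cell populations sequenced at different times (Schiebinger et al., 2019). In microscopy it measures the proximity of two kinds of molecules (Tameling et al., 2021). The summaries reported in such studies are averages $\int\eta\,d\pi$ of a test function $\eta$ under the optimal coupling $\pi$, and they are computed from samples of the two marginals. Balakrishnan et al. (2025) list limit laws for these averages among the inferential goals of the field.

Such limit laws are known when the problem is discrete or regularized. Klatt et al. (2022) treat finite spaces, and Sadhu et al. (2024) treat semidiscrete maps. For the entropic coupling, central limit theorems were conjectured by Harchaoui et al. (2024) and proved by González-Sanz et al. (2022); see also Goldfeld et al. (2024).

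For two $s$-Hölder densities, the optimal map is estimable in $L_2$ at rate $n^{-(1+s)/(2s+d)}$ (Hütter and Rigollet, 2021; Manole et al., 2024), which is never parametric when $d\ge3$. Linearizations of the Monge–Ampère equation, going back to Loeper (2005), yield pointwise central limit theorems for the map (Manole et al., 2023; González-Sanz and Sheng, 2024). More recently, González-Sanz et al. (2026) obtained a functional limit for empirical potentials, and Kono (2026) proved Gaussian limits and efficiency for empirical transport functionals with a known source law. The transport cost is efficiently estimable when $s>d/2-2$ (Manole et al., 2024). The cost is a special average, however, because the coupling minimizes it. To our knowledge, neither the minimax rate nor the root-$n$ threshold has been determined for general averages of the coupling.

We determine both by means of a posterior correction. Yiu et al. (2025) proposed adding to each posterior draw a Bayesian bootstrap average of the efficient influence function (EIF). Schmidt and Wikle (2026) showed, for stochastic intervention effects, how to calibrate this correction: restrict attention to a set of high posterior mass, prove that the EIF is stable in the nuisance functions on that set, and clip the draws. Like them, we calibrate this correction, here for the coupling, whose EIF solves an elliptic equation. A stability bound of first order covers only $s>d/2-1$. We prove stability bounds of every order and use them to continue the correction down to $s^*(d)$. Matching lower bounds show that no procedure goes further.

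Several other ingredients are borrowed. Higher-order corrections with products of frequencies truncated come from Kerkyacharian and Picard (1996) and Robins et al. (2008). Taylor expansions evaluated on independent subsamples appear in Koltchinskii and Li (2023). Our lower bounds use the random signs of Ingster (1987) and the moment matching of Lepski et al. (1999). We claim no novelty for the first-order linearization.

Section 2 defines the estimand and the correction. Section 3 gives the Bernstein–von Mises (BvM) theorem, Section 4 the minimax rate, and Section 5 the limitations. Proofs are in the Supplementary Material.

## 2 Optimal Transport Couplings

### 2.1 Notation and Preliminaries

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$ with $d\ge3$. For $t>0$ and $L>1$, let $\mathcal P_t(L)$ be the set of pairs $\theta=(p,q)$ of probability densities on $\mathbb T$ with $C^t$ norms at most $L$ and $p,q\ge1/L$. We observe i.i.d. pairs $Z_i=(X_i,Y_i)$, $i\le n$, from $P_0=p_0\otimes q_0$, where $\theta_0=(p_0,q_0)\in\mathcal P_s(L)$.

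Operators act on pairs componentwise, and the norm of a pair is the sum of the two norms. We write $\langle\phi,h\rangle=\int\phi^ph^p+\int\phi^qh^q$ and identify a pair $\phi$ with the function $\phi^p(x)+\phi^q(y)$. For mean-zero $h$, put $|h|_r=\|\nabla\Delta^{-1}h\|_{L_r}$.

Fix a smooth even function that equals one on the unit ball and vanishes outside the ball of radius two. Let $S_\lambda$ be the Fourier multiplier obtained by dilating it by $\lambda$. A function has *degree* $\lambda$ if its Fourier coefficients vanish for $|k|>\lambda$. We use Bernstein's inequality $\|\nabla f\|_r\lesssim\lambda\|f\|_r$ for such functions. We also use the standard bounds, for $f$ in a ball of $C^t$ and $0\le t'<t$,
$$\|f-S_\lambda f\|_{C^{t'}}\lesssim\lambda^{t'-t},\qquad |(S_\lambda-S_{\lambda/2})f|_\infty\lesssim\lambda^{-1-t}.\tag{1}$$

### 2.2 Coupling Functionals and Their Influence Functions

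The following result is due to Cordero-Erausquin (1999) and Caffarelli (1992); see Manole et al. (2024, Section 2.2).

**Proposition 2.1.** *Let $t>0$ be a non-integer and $\theta\in\mathcal P_t(L)$. There is a unique mean-zero periodic $u$ such that $|x|^2/2+u$ is convex and $T=\mathrm{id}+\nabla u$ pushes $p$ to $q$. This map is optimal for the squared distance on $\mathbb T$ and solves $q(T)\det DT=p$. Moreover, $\|u\|_{C^{2+t}}\le C$ and $C^{-1}I\le DT\le CI$, with $C$ depending only on $(t,L,d)$.*

The optimal coupling $\pi_\theta$ is the law of $(X,T(X))$ for $X\sim p$. For smooth $\eta:\mathbb T^2\to\mathbb R$, our estimand is
$$\psi_\eta(\theta)=\int\eta\,d\pi_\theta=\int\eta(x,T(x))\,p(x)\,dx .$$
We drop the subscript $\eta$ when it is fixed. We call $\eta$ *rotational* if the vector field $x\mapsto\nabla_y\eta(x,x)$ is not the gradient of a periodic function.

*Example One* (Transfer between regions). If $\eta(x,y)=\alpha(x)\beta(y)$ for smooth cutoffs $\alpha,\beta$, then $\psi_\eta$ measures the mass sent from one region to another. This $\eta$ is rotational whenever $\nabla\alpha$ and $\nabla\beta$ are linearly independent at some point.

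*Example Two* (Net drift). The function $\eta(x,y)=\sin\{2\pi(y_1-x_1)\}$ measures net displacement along the first axis and is rotational.

Let $J=(\det DT)(DT)^{-1}$, $A=q(T)J$ and $V(x)=\nabla_y\eta(x,T(x))$. Let $z$ be the mean-zero solution of $\operatorname{div}(A\nabla z)=\operatorname{div}(pV)$, and define
$$\phi_\theta(x,y)=\eta(x,T(x))-z(x)+z(T^{-1}(y))-\psi(\theta).$$
This function has mean zero under $p\otimes q$.

**Lemma 2.2.** *Let $t>0$ be a non-integer. On $\mathcal P_t(L)$ we have $\|\phi_\theta\|_{C^{1+t}}\lesssim\|\eta\|_{C^{\lceil t\rceil+1}}$, the map $\theta\mapsto\phi_\theta$ is continuous for uniform convergence, and*
$$\psi(\theta')-\psi(\theta)=\int_0^1\langle\phi_{\theta+\tau(\theta'-\theta)},\theta'-\theta\rangle\,d\tau.\tag{2}$$

Smooth perturbations are dense in the tangent space of the two-sample model, so $\phi_\theta$ is the EIF.

### 2.3 A Higher-Order Posterior Correction

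For smooth positive $\theta$ and smooth mean-zero pairs $h_i$, let $D^m\psi(\theta)[h_1,\dots,h_m]$ denote the mixed derivative of $\psi(\theta+\sum t_ih_i)$ at $t=0$. Fix a tuning constant $\zeta\in(0,\min\{s,1\})$ and set
$$N=\lfloor n/\log n\rfloor,\quad M=\lceil(2s+d)/\zeta\rceil,\quad \mu=N^{1/(2s+d)},\quad\rho=\mu^{-1-s}.$$
Let $\Lambda$ be the largest number of the form $2^j\mu$ with
$$\Lambda\le\min\{\mu^{1+s-\zeta},\,N^{2/(4s+d)}\},\tag{3}$$
and let $\mathcal D=\{\mu,2\mu,\dots,\Lambda\}$. Put $S^\circ_\mu=S_\mu$, and $S^\circ_\lambda=S_\lambda-S_{\lambda/2}$ for $\lambda>\mu$.

Let $\mathcal K_m$ be the set of tuples in $\mathcal D^m$ that satisfy, after sorting as $\lambda_1\ge\dots\ge\lambda_m$,
$$\prod_{l=2}^m(\lambda_l/\mu)\le\Lambda/\mu.\tag{4}$$
Take disjoint folds $I_0,\dots,I_M$ of size $N$. Let $\mathbb P^l$ be the pair of empirical marginals of fold $I_l$, and let $I=\{1,\dots,n\}\setminus I_0$.

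**Algorithm 1** (Corrected posterior sampling).

1. Draw a pair of laws $P$ from an initial posterior $\Pi(\cdot\mid Z_{I_0})$ and set $\vartheta=S_\mu P$. If $\vartheta$ is not strictly positive, replace it by $(1,1)$.
2. Independently draw uniform Dirichlet weights $(W_i)_{i\in I}$.
3. Set $\hat\delta^l_\mu=S_\mu\mathbb P^l-\vartheta$, and $\hat\delta^l_\lambda=S^\circ_\lambda\mathbb P^l$ for $\lambda>\mu$.
4. Return
$$\tilde\psi_\eta=\psi_\eta(\vartheta)+\sum_{i\in I}W_i\phi_\vartheta(Z_i)+\sum_{m=2}^M\frac1{m!}\sum_{\mathcal K_m}D^m\psi_\eta(\vartheta)[\hat\delta^1_{\lambda_1},\dots,\hat\delta^m_{\lambda_m}].$$

The first two terms form the one-step posterior of Yiu et al. (2025). The output is linear in $\eta$, so each draw defines a distribution $\tilde\pi:\eta\mapsto\tilde\psi_\eta$ on $\mathbb T^2$.

## 3 Semiparametric Bernstein–von Mises Theory for Couplings

### 3.1 BvM Result

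The prior enters only through one contraction requirement.

**Assumption 1.** Let $\mathcal S_n=\{P:|S_\mu P-S_\mu\theta_0|_\infty\le\rho\log n\}$. For large $n$, $\mathbb E\,\Pi(\mathcal S_n^c\mid Z_{I_0})\le1/n$ uniformly over $\theta_0\in\mathcal P_s(L)$.

Let $\Phi(Z)$ be the linear functional that maps $\eta$ to the EIF of $\psi_\eta$ at $\theta_0$, evaluated at $Z$. The efficient centering is $\hat\pi_n=\pi_{\theta_0}+n^{-1}\sum_{i\le n}\Phi(Z_i)$.

**Theorem 3.1.** *Let $s>s^*(d)$ and let Assumption 1 hold. Choose $\zeta$ so that $(1+2s)(1+s-\zeta)>s+d/2$, and let $r>M+1+d$. Then, as laws on the Sobolev space $H^{-r}(\mathbb T^2)$,*
$$d_{BL}\Big(\mathcal L\big(\sqrt n(\tilde\pi-\hat\pi_n)\mid Z_{1:n}\big),\ \mathcal N(0,\operatorname{Cov}\Phi)\Big)\xrightarrow{P_0}0,$$
*where $d_{BL}$ is the bounded Lipschitz distance.*

In particular, for every smooth $\eta$ with nonzero EIF, central credible intervals for $\psi_\eta$ have asymptotically nominal coverage and efficient length. The theorem rests on the following expansion, which holds for every $s>0$.

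**Proposition 3.2.** *Let $s'\in(0,s)$ be a non-integer, and define $R_n$ by*
$$\tilde\psi_\eta=\psi_\eta(\theta_0)+\sum_{i\in I}W_i\{\phi_\vartheta(Z_i)-P_0\phi_\vartheta\}+R_n .$$
*For large $n$, uniformly over $\theta_0\in\mathcal P_s(L)$ and $P\in\mathcal S_n$,*
$$\mathbb E[R_n^2\mid P]^{1/2}\lesssim\|\eta\|_{C^{M+1}}(\log n)^C\big(\Lambda^{-1-s-s'}+N^{-1/2}\mu^{-s}\big).$$

The main step is a bound on $D^m\psi$ in directions of degree $\lambda$, of the form $\lambda^{m-1}\prod_i|h_i|_{r_i}$ (Lemma S2). Since $\vartheta$ is within about $\rho$ of the truth in these norms, the Taylor series is useful up to frequency $1/\rho$. This explains the first constraint in (3). The second constraint balances bias against the variance of the quadratic term. Rule (4) discards the higher-order terms that are too noisy to estimate, and these turn out to be negligible.

### 3.2 Verification of the Posterior Condition

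**Lemma 3.3.** *Assumption 1 holds when the two marginals have independent Bayesian bootstrap posteriors (Rubin, 1981).*

## 4 Minimax Optimality

Write
$$\kappa_1=\frac{4s+2}{4s+d},\qquad\kappa_2=\frac{(1+s)(1+2s)}{2s+d}.$$
Both exceed $1/2$ exactly when $s>s^*(d)$.

**Theorem 4.1.** *Let $d\ge3$, $s>0$, $L>1$ and $\varepsilon>0$, and let $\eta$ be smooth.*

*(a) Let $\hat\psi$ be the conditional mean, given the data, of $\tilde\psi_\eta$ clipped to $[-\|\eta\|_\infty,\|\eta\|_\infty]$. Under Assumption 1, for $\zeta$ small enough,*
$$\sup_{\theta_0\in\mathcal P_s(L)}\mathbb E|\hat\psi-\psi_\eta(\theta_0)|\lesssim n^{-1/2}+n^{-\min\{\kappa_1,\kappa_2\}+\varepsilon}.$$

*(b) If $\eta$ is rotational, then, with the infimum over all estimators,*
$$\inf_{\check\psi}\sup_{\theta_0\in\mathcal P_s(L)}\mathbb E|\check\psi-\psi_\eta(\theta_0)|\gtrsim n^{-1/2}+n^{-\kappa_1}+n^{-\kappa_2-\varepsilon}.$$

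The exponent $\kappa_1$ comes from a bilinear interaction between fine oscillations of $p$ and of $q$, and it produces an elbow like that of Bickel and Ritov (1988). The exponent $\kappa_2$ comes from misalignment. Oscillations of $p$ and $q$ interact according to their relative phase after transport, and this phase cannot be learned when the wavelength is below the uncertainty in $T$. Misalignment determines $s^*(d)$ for $d\le6$.

Two consequences stand out. In dimensions three and four, the cost is root-$n$ estimable for every $s>0$ (Manole et al., 2024), whereas the coupling requires $s\ge(\sqrt2-1)/2$ and $s\ge(\sqrt3-1)/2$, respectively. Also, $\kappa\to1/d$ as $s\to0$, so at very low smoothness a single average is essentially as hard to estimate as the entire map.

## 5 Discussion

We have identified the smoothness needed for root-$n$ inference on an unregularized coupling, given a corrected posterior that is calibrated above this threshold, and found the minimax exponent below it.

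The results have limits. They concern the torus and smooth test functions, so they do not cover boundaries or the indicator functions in the colocalization curve of Tameling et al. (2021). Below the threshold, the bounds match only up to $n^{o(1)}$, and we do not decide whether root-$n$ estimation is possible at $s=s^*(d)$. The procedure needs a lower bound on $s$ and, unlike that of Schmidt and Wikle (2026), it splits the sample. We have not studied its numerical performance.

## References

- Balakrishnan, S., Manole, T. and Wasserman, L. (2025). Statistical inference for optimal transport maps: recent advances and perspectives. arXiv:2506.19025.
- Bickel, P. and Ritov, Y. (1988). Estimating integrated squared density derivatives. *Sankhyā A* 50.
- Caffarelli, L. (1992). The regularity of mappings with a convex potential. *J. Amer. Math. Soc.* 5.
- Cordero-Erausquin, D. (1999). Sur le transport de mesures périodiques. *C. R. Acad. Sci. Paris* 329.
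- Giaquinta, M. and Martinazzi, L. (2012). *An Introduction to the Regularity Theory for Elliptic Systems, Harmonic Maps and Minimal Graphs.* Edizioni della Normale.
- Goldfeld, Z., Kato, K., Rioux, G. and Sadhu, R. (2024). Limit theorems for entropic optimal transport maps and Sinkhorn divergence. *Electron. J. Stat.* 18.
- González-Sanz, A., Loubes, J.-M. and Niles-Weed, J. (2022). Weak limits of entropy regularized optimal transport; potentials, plans and divergences. arXiv:2207.07427.
- González-Sanz, A., Mordant, G. and Sheng, S. (2026). Empirical optimal transport potentials: fast rates and a functional central limit theorem. arXiv:2608.00649.
- González-Sanz, A. and Sheng, S. (2024). Linearization of Monge–Ampère equations and statistical applications. arXiv:2408.06534.
- Harchaoui, Z., Liu, L. and Pal, S. (2024). Asymptotics of discrete Schrödinger bridges via chaos decomposition. *Bernoulli* 30.
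- Hütter, J.-C. and Rigollet, P. (2021). Minimax estimation of smooth optimal transport maps. *Ann. Statist.* 49.
- Ingster, Y. (1987). Minimax testing of nonparametric hypotheses on a distribution density in the $L_p$ metrics. *Theory Probab. Appl.* 31.
- Kerkyacharian, G. and Picard, D. (1996). Estimating nonquadratic functionals of a density using Haar wavelets. *Ann. Statist.* 24.
- Klatt, M., Munk, A. and Zemel, Y. (2022). Limit laws for empirical optimal solutions in random linear programs. *Ann. Oper. Res.* 315.
- Koltchinskii, V. and Li, M. (2023). Functional estimation in high-dimensional and infinite-dimensional models. arXiv:2310.16129.
- Kono, H. (2026). Central limit theorems for optimal transport functionals. arXiv:2610.27857.
- Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113.
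- Loeper, G. (2005). On the regularity of the polar factorization for time dependent maps. *Calc. Var.* 22.
- Manole, T., Balakrishnan, S., Niles-Weed, J. and Wasserman, L. (2023). Central limit theorems for smooth optimal transport maps. arXiv:2312.12407.
- Manole, T., Balakrishnan, S., Niles-Weed, J. and Wasserman, L. (2024). Plugin estimation of smooth optimal transport maps. *Ann. Statist.* 52.
- Præstgaard, J. and Wellner, J. (1993). Exchangeably weighted bootstraps of the general empirical process. *Ann. Probab.* 21.
- Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2.
- Rubin, D. (1981). The Bayesian bootstrap. *Ann. Statist.* 9.
- Sadhu, R., Goldfeld, Z. and Kato, K. (2024). Stability and statistical inference for semidiscrete optimal transport maps. *Ann. Appl. Probab.* 34.
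- Schiebinger, G. et al. (2019). Optimal-transport analysis of single-cell gene expression identifies developmental trajectories in reprogramming. *Cell* 176.
- Schmidt, T. M. and Wikle, N. B. (2026). Calibrated Bayesian inference for stochastic intervention effects. arXiv:2608.02924.
- Tameling, C. et al. (2021). Colocalization for super-resolution microscopy via optimal transport. *Nat. Comput. Sci.* 1.
- Tsybakov, A. (2009). *Introduction to Nonparametric Estimation.* Springer.
- Yiu, A., Fong, E., Holmes, C. and Rousseau, J. (2025). Semiparametric posterior corrections. *J. R. Stat. Soc. B* 87.

## Supplementary Material

### S1 Derivatives of the Transport Map

We use interior Schauder estimates and two standard bounds for $\operatorname{div}(A\nabla z)=\operatorname{div}F$ on $\mathbb T$ (Giaquinta and Martinazzi, 2012, Chapters 5 and 7). If $A$ is symmetric, uniformly elliptic and bounded in $C^t$ for a non-integer $t>0$, then
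$$\|\nabla z\|_{C^t}\lesssim\|F\|_{C^t},\qquad\|\nabla z\|_r\lesssim\|F\|_r\quad(1<r<\infty).\tag{5}$$

For $\lambda\ge1$, define $\|f\|_{l,r}=\sum_{i\le l}\lambda^{-i}\|\nabla^if\|_r$. These norms obey Hölder's inequality for products, up to constants depending on $l$. Call $\theta$ *regular at scale $\lambda$* if $\theta\in\mathcal P_t(L')$ and $\|\theta\|_{l,\infty}\le C_l$ for all $l$. The non-integer $t$ and the constants $L'$ and $C_l$ are fixed, and no implied constant depends on $\lambda$.

**Lemma S1.** *Let $\theta$ be regular at scale $\lambda$, and let $l\ge0$.*

*(i) The $\|\cdot\|_{l,\infty}$ norms of $DT$, $D(T^{-1})$, $J$ and $A$ are bounded. Composition with $T$ or $T^{-1}$ is bounded for $\|\cdot\|_{l,r}$, $1\le r\le\infty$.*

*(ii) If $\operatorname{div}(A\nabla z)=\operatorname{div}F$, then $\|\nabla z\|_{l,r}\lesssim\|F\|_{l,r}$ for $1<r<\infty$.*

*Proof.* Let $\varphi=|x|^2/2+u$, fix $x_0$, and put
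$$\tilde\varphi(y)=\lambda^2\{\varphi(x_0+y/\lambda)-\varphi(x_0)-T(x_0)\cdot y/\lambda\}.$$
By Proposition 2.1, $\tilde\varphi$ is bounded in $C^{2+\min\{t,1/2\}}$ on the unit ball and its Hessian is bounded below. It solves
$$\log\det\nabla^2\tilde\varphi=\log\tilde p-\log\tilde q(\nabla\tilde\varphi),$$
where $\tilde p=p(x_0+\cdot/\lambda)$ and $\tilde q=q(T(x_0)+\cdot/\lambda)$ are bounded below and have bounded derivatives of all orders. Differentiating this equation and iterating the interior Schauder estimate bounds every derivative of $\tilde\varphi$ at $0$. This is the bound on $DT$. Exchanging $p$ and $q$ gives the bound on $D(T^{-1})$. The rest of (i) follows from the chain rule and a change of variables.

For (ii), the case $l=0$ is (5). Differentiate the equation $l$ times and move the terms containing derivatives of $A$ into $F$. Then (5), part (i) and induction on $l$ give the claim. ∎

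Let $\theta$ be smooth and positive, and let $h=(\operatorname{div}v^p,\operatorname{div}v^q)$ be smooth. The rows of $J$ are divergence-free, so the derivative of $q(T)\det DT$ with respect to $u$ is the operator $\operatorname{div}(A\nabla\cdot)$. This is an isomorphism between mean-zero Hölder spaces. By the implicit function theorem, $u$ depends smoothly on finite-dimensional smooth perturbations of $\theta$. Its derivative $\dot u$ in direction $h$ solves
$$\operatorname{div}(A\nabla\dot u)=h^p-h^q(T)\det DT=\operatorname{div}\{v^p-Jv^q(T)\}.\tag{6}$$

**Lemma S2.** *Let $\theta$ be regular at scale $\lambda$, and let $r_1,\dots,r_m\in(1,\infty)$ satisfy $\sum1/r_i<1$. Let $h_i=\operatorname{div}v_i$, with $\|v_i\|_{l,r_i}\le C_lb_i$ for all $l$. For nonempty $\alpha\subset\{1,\dots,m\}$, let $\partial_\alpha$ be the mixed derivative in the directions $(h_i)_{i\in\alpha}$, and put $1/r_\alpha=\sum_{i\in\alpha}1/r_i$ and $B_\alpha=\prod_{i\in\alpha}(\lambda b_i)$. Then, for all $l$,*
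$$\|\nabla\partial_\alpha u\|_{l,r_\alpha}\lesssim B_\alpha/\lambda,\tag{7}$$
*and, for $m\ge2$,*
$$|D^m\psi(\theta)[h_1,\dots,h_m]|\lesssim\|\eta\|_{C^m}\,\lambda^{m-1}\prod_{i=1}^mb_i.\tag{8}$$

*Proof.* We prove (7) by induction on $|\alpha|$, for all $l$ simultaneously. Pick $i\in\alpha$ and let $\alpha'=\alpha\setminus\{i\}$. Apply $\partial_{\alpha'}$ to (6) with $h=h_i$. This gives $\operatorname{div}(A\nabla\partial_\alpha u)=\operatorname{div}F$, where
$$F=\partial_{\alpha'}\{v_i^p-Jv_i^q(T)\}-\sum_{\beta\subsetneq\alpha'}(\partial_{\alpha'\setminus\beta}A)\,\nabla\partial_{\beta\cup\{i\}}u .$$
If $\alpha'$ is empty, Lemma S1(i) gives $\|F\|_{l,r_i}\lesssim b_i$. Otherwise, let $\beta\subset\alpha'$ be nonempty. For a fixed function $f$, the derivative $\partial_\beta\{f(T)\}$ is the sum, over partitions $\beta_1,\dots,\beta_j$ of $\beta$, of
$$(\nabla^jf)(T)[\nabla\partial_{\beta_1}u,\dots,\nabla\partial_{\beta_j}u].$$
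The $j$ derivatives of $f$ contribute $\lambda^j$, and the induction hypothesis contributes $\lambda^{-j}B_\beta$. Hence
$$\|\partial_\beta\{f(T)\}\|_{l,r'}\lesssim\|f\|_{l+|\beta|,r}\,B_\beta,\qquad 1/r'=1/r+1/r_\beta .$$
The matrix $J$ is a polynomial in $\nabla^2u$, so the induction hypothesis also gives $\|\partial_\beta J\|_{l,r_\beta}\lesssim B_\beta$. The density $q$ is affine in the perturbation, and $\|h_j\|_{l,r_j}\lesssim\lambda b_j$. The product rule therefore gives $\|\partial_\beta A\|_{l,r_\beta}\lesssim B_\beta$. Altogether,
$$\|F\|_{l,r_\alpha}\lesssim b_iB_{\alpha'}=B_\alpha/\lambda,$$
and Lemma S1(ii) proves (7).

For (8), take $\alpha=\{1,\dots,m\}$ and write
$$\partial_\alpha\psi=\int p\,\partial_\alpha\{\eta(x,T)\}+\sum_i\int h_i^p\,\partial_{\alpha\setminus\{i\}}\{\eta(x,T)\}.$$
By the partition formula and (7), $\|\partial_\beta\{\eta(x,T)\}\|_{r_\beta}\lesssim\|\eta\|_{C^m}B_\beta/\lambda$ for nonempty $\beta$. Hölder's inequality completes the proof. ∎

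If $\theta\in\mathcal P_t(L')$ and all the $h_i$ have degree $2\lambda$, Bernstein's inequality shows that Lemma S2 applies with $v_i=\nabla\Delta^{-1}h_i$ and $b_i=|h_i|_{r_i}$.

### S2 Proof of Lemma 2.2

By Proposition 2.1, $A$ is bounded in $C^t$, and $T$ and $T^{-1}$ are bounded in $C^{1+t}$. The norm bound then follows from (5).

Suppose $\theta_k\to\theta$ uniformly in $\mathcal P_t(L)$. The corresponding $u_k$ and $z_k$ are precompact in $C^2$ and $C^1$, and their limits solve the equations for $\theta$. By uniqueness, $\psi(\theta_k)\to\psi(\theta)$ and $\phi_{\theta_k}\to\phi_\theta$ uniformly.

For smooth $\theta$ and $h$, the equation for $z$ and (6) give
$$\int pV\cdot\nabla\dot u=\int A\nabla z\cdot\nabla\dot u=-\int zh^p+\int z(T^{-1})h^q .$$
Adding $\int\eta(x,T)h^p$ shows that $D\psi(\theta)[h]=\langle\phi_\theta,h\rangle$. This proves (2) for smooth pairs. The general case follows by mollifying with a nonnegative kernel and using continuity. ∎

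### S3 Proof of Proposition 3.2

We condition on $P\in\mathcal S_n$. In the error bounds, $\lesssim$ also absorbs $\|\eta\|_{C^{M+1}}$ and powers of $\log n$. By Bernstein's inequality and (1),
$$\|S_\mu P-\theta_0\|_{C^{s'}}=O(\mu^{s'-s}\log n)\to0 .$$
So for large $n$ we have $\vartheta=S_\mu P$, and $\vartheta$, $S_\Lambda\theta_0$ and $\theta_0$ lie in a fixed convex set $\mathcal P_{s'}(L')$. From (3),
$$\Lambda\rho\le\mu^{-\zeta},\qquad\Lambda\le\mu^2,\qquad\Lambda^{d/2-1}/N\le\Lambda^{-1-2s}.\tag{9}$$

Put $\delta_\mu=S_\mu\theta_0-\vartheta$, and $\delta_\lambda=S^\circ_\lambda\theta_0$ for $\lambda>\mu$. Then $|\delta_\lambda|_\infty\lesssim\lambda^{-1-s}$ on $\mathcal D$, and $\delta:=\sum_\lambda\delta_\lambda=S_\Lambda\theta_0-\vartheta$ satisfies $|\delta|_\infty\lesssim\rho$. With $H$ denoting the double sum in Algorithm 1,
$$R_n=\psi(\vartheta)+\langle\phi_\vartheta,\theta_0-\vartheta\rangle+H-\psi(\theta_0).$$

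**Step 1: Truncation.** The pair $\theta_0-S_\Lambda\theta_0$ is orthogonal to functions of degree $\Lambda$. For $\theta\in\mathcal P_{s'}(L')$, Lemma 2.2 and (1) therefore give
$$|\langle\phi_\theta,\theta_0-S_\Lambda\theta_0\rangle|=|\langle\phi_\theta-S_{\Lambda/2}\phi_\theta,\theta_0-S_\Lambda\theta_0\rangle|\lesssim\Lambda^{-1-s'-s}.$$
By (2), we may replace $\theta_0$ by $S_\Lambda\theta_0$ in both places where it appears in $R_n$, at this cost.

**Step 2: Taylor expansion.** Expand $\psi(\vartheta+\delta)$ to order $M$. By (8) at scale $\Lambda$ and (9), the remainder is
$$\lesssim\Lambda^M\rho^{M+1}\le\mu^{-\zeta M}\le1/N\le\Lambda^{-1-2s}.$$
It remains to compare $H$ with
$$\sum_{m=2}^M\frac1{m!}\sum_{\mathcal D^m}D^m\psi(\vartheta)[\delta_{\lambda_1},\dots,\delta_{\lambda_m}].$$
There are $O((\log n)^M)$ tuples, so we treat them one at a time. By symmetry we sort each as $\lambda_1\ge\dots\ge\lambda_m$. Distinct slots still use distinct folds.

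**Step 3: Discarded tuples.** If (4) fails, then $m\ge3$. By (8) at scale $\lambda_1$ and $\lambda_1\rho\le1$, the term is
$$\lesssim\lambda_1^{m-2-s}\rho^{m-1}(\mu/\Lambda)^{1+s}\le\lambda_1^{1-s}\rho\,\Lambda^{-1-s}.$$
If $s\le1$, then $\lambda_1^{1-s}\rho\le\Lambda^{1-s}\rho\le\Lambda^{-s}$. If $s>1$, then $\lambda_1^{1-s}\rho\le\mu^{-2s}\le\Lambda^{-s}$. In both cases the term is $\lesssim\Lambda^{-1-2s}$.

**Step 4: Retained tuples.** The entry in slot $l$ is $\delta_{\lambda_l}+\xi_l$, where the $\xi_l$ are independent and centered. By multilinearity, the error is a sum of terms in which a nonempty set of slots carries $\xi_l$ and the other slots carry $\delta_{\lambda_l}$. Fix one such term, and let $i$ be its first noisy slot.

For a mean-zero pair $g$,
$$\operatorname{Var}\langle g,\xi_l\rangle\le(L/N)\|S^\circ_{\lambda_l}g\|_2^2 .$$
So the covariance of $\xi_l$ is dominated by that of $G_l=(L/N)^{1/2}S^\circ_{\lambda_l}\mathbb W_l$, where the $\mathbb W_l$ are independent pairs of Gaussian white noises with the constant mode removed. The second moment of a multilinear form in independent centered vectors is monotone in each covariance. We may therefore replace each $\xi_l$ by $G_l$.

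The pointwise variance of $\nabla\Delta^{-1}G_l$ is $\lesssim N^{-1}\sum_{0<|k|\le2\lambda_l}|k|^{-2}$. Since $d\ge3$,
$$\mathbb E\big[|G_l|_{4m}^2\big]^{1/2}\lesssim\sigma_{\lambda_l},\qquad\sigma_\lambda:=N^{-1/2}\lambda^{d/2-1}=\rho(\lambda/\mu)^{d/2-1}\ge\lambda^{-1-s}.$$
Conditionally on the other slots, the term is a linear functional of $G_i$. Its variance is $L/N$ times the squared $L_2$ operator norm of $g\mapsto D^m\psi(\vartheta)[\dots,S^\circ_{\lambda_i}g,\dots]$. We have $|S^\circ_{\lambda_i}g|_2\lesssim c_i\|g\|_2$, where $c_i=1/\lambda_i$ if $\lambda_i>\mu$ and $c_i=1$ otherwise. Apply (8) with $r_i=2$ and $r_l=4m$ for $l\ne i$. The root mean square of the term is
$$\lesssim\lambda_1^{m-1}N^{-1/2}c_i\prod_{l<i}\lambda_l^{-1-s}\prod_{l>i}\sigma_{\lambda_l}.\tag{10}$$

Suppose $\lambda_i>\mu$. If $i\ge2$, then $\lambda_1^{-1-s}\lambda_i^{-1}\le\lambda_1^{-1}\sigma_{\lambda_i}$. So for every $i$, (4) and (9) bound (10) by
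$$N^{-1/2}\lambda_1^{m-2}\prod_{l\ge2}\sigma_{\lambda_l}\le N^{-1/2}(\Lambda\rho)^{m-2}\sigma_\Lambda\le\Lambda^{-1-2s}.$$
Suppose instead that $\lambda_i=\mu$. Then $\sigma_{\lambda_l}=\rho$ for $l>i$, and (10) is at most
$$N^{-1/2}\lambda_1^{-s}(\lambda_1\rho)^{m-2}\le N^{-1/2}\mu^{-s}.\qquad∎$$

### S4 Proofs of the Upper Bounds

**Proof of Theorem 4.1(a).** Given $P$, the observations in $I$ are i.i.d. from $P_0$, and $\mathbb E\sum_iW_i^2=2/(|I|+1)$. By Lemma 2.2, the weighted sum in Proposition 3.2 has second moment $O(1/n)$ on $\mathcal S_n$. By (3), $\Lambda^{-1-s-s'}(\log n)^C\lesssim n^{-\min\{\kappa_1,\kappa_2\}+\varepsilon}$ once $\zeta$ and $s-s'$ are small. Also, $N^{-1/2}\mu^{-s}(\log n)^C=o(n^{-1/2})$. Clipping cannot increase the error, and it limits the contribution of $\mathcal S_n^c$ to $O(1/n)$. Jensen's inequality finishes the proof. ∎

**Proof of Theorem 3.1.** For $s'$ close to $s$, the bound in Proposition 3.2 is $o(n^{-1/2})\|\eta\|_{C^{M+1}}$. By Lemma 2.2, $\phi_\vartheta\to\phi_{\theta_0}$ uniformly over $\mathcal S_n$. Consider
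$$E_n(\eta)=\sqrt n\Big\{\tilde\psi_\eta-\psi_\eta(\theta_0)-\sum_{i\in I}W_i\Phi(Z_i)(\eta)\Big\}.$$
By the variance calculation above, $\mathbb E[E_n(\eta)^2\mathbf 1_{\mathcal S_n}]$ tends to zero for each $\eta$ and is $\lesssim\|\eta\|_{C^{M+1}}^2$.

Sum over the real Fourier basis of $\mathbb T^2$ with weights $(1+|k|)^{-2r}$. Since $r>M+1+d$, dominated convergence gives $\mathbb E[\|E_n\|_{H^{-r}}^2\mathbf 1_{\mathcal S_n}]\to0$. The same summation shows that $\Phi$ is bounded in $H^{-r}$.

Because $N/n\to0$, the averages of $\Phi(Z_i)$ over $I$ and over the whole sample differ by $o_{P_0}(n^{-1/2})$. Hence $\sqrt n(\tilde\pi-\hat\pi_n)$ differs by a term tending to zero in probability from
$$\sqrt n\sum_{i\in I}(W_i-1/|I|)\Phi(Z_i).$$
A bounded Hilbert-valued variable satisfies the central limit theorem. By Præstgaard and Wellner (1993), its Bayesian bootstrap converges conditionally, in probability, to the same Gaussian law. ∎

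**Proof of Lemma 3.3.** Consider the first marginal, and write the weights as $\omega_i/\sum_j\omega_j$ with i.i.d. standard exponential $\omega_i$. The kernel $\Gamma$ of $\nabla\Delta^{-1}S_\mu$ satisfies $\|\Gamma\|_2^2\lesssim\mu^{d-2}$ and $\|\Gamma\|_\infty\lesssim\mu^{d-1}$. For fixed $x$ and $j\ge2$, each coordinate of the centered variable $\omega_i\{\Gamma(x-X_i)-\Gamma*p_0(x)\}$ has $j$th absolute moment at most $j!\,C\mu^{d-2}(C\mu^{d-1})^{j-2}$.

By Bernstein's exponential inequality, the average over $I_0$ exceeds $c\rho\log n$ with probability at most $2\exp(-c'\min\{\log^2n,\mu^s\log n\})$. A trigonometric polynomial of degree $2\mu$ is bounded by twice its maximum over a suitable grid of $O(\mu^d)$ points. A union bound, together with $\Pr(\sum_j\omega_j<N/2)\le e^{-c''N}$, gives the claim. ∎

### S5 Proof of the Lower Bounds

We use the following form of the method of fuzzy hypotheses (Tsybakov, 2009, Theorem 2.15). Suppose two priors on the model induce laws of the data within total variation $1/2$. Suppose also that $\psi$ concentrates under them, with error $o_P(\Delta_n)$, at two values that are $\Delta_n$ apart. Then the minimax risk is $\gtrsim\Delta_n$.

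**Reduction.** Write $\nabla_y\eta(x,x)=\nabla z_0+w$ with $\operatorname{div}w=0$. Since $\eta$ is rotational, we may assume $w_1\not\equiv0$ after relabeling coordinates. Replace $\eta$ by
$$\eta(x,y)-\eta(x,x)-z_0(y)+z_0(x).$$
This changes $\psi$ by a linear functional of $\theta$ that is estimable at rate $n^{-1/2}$, so it does not affect lower bounds of larger order. From now on,
$$\eta(x,x)=0,\qquad\nabla_y\eta(x,x)=w(x),\qquad\operatorname{div}w=0 .$$

**Lemma S3.** *Let $\bar\theta=(\bar p,1)$ have map $\bar T=\mathrm{id}+\nabla\bar u$, with $\|\nabla\bar u\|_\infty+\|\nabla^2\bar u\|_\infty\lesssim a\le1$. Let $h=(\Delta f,\Delta g)$, with $\|\nabla f\|_{l,\infty}+\|\nabla g\|_{l,\infty}\le C_lb/\lambda$ for all $l$. If $\bar\theta$ and $\bar\theta+h$ are regular at scale $\lambda$, then*
$$\psi(\bar\theta+h)=\psi(\bar\theta)+\langle\phi_{\bar\theta},h\rangle-\int\Delta f\;w\cdot\nabla(g\circ\bar T)+O\big((a+b+\lambda^{-1})\,b^2/\lambda\big).$$

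*Proof.* By (8), the third derivative along the segment is $O(b^3/\lambda)$. The second derivative at $\bar\theta$ is
$$\int\bar p\,\nabla_y^2\eta[\nabla\dot u,\nabla\dot u]+\int\bar pV\cdot\nabla\ddot u+2\int\Delta f\;V\cdot\nabla\dot u .$$
By (7), $\|\nabla\dot u\|_2\lesssim b/\lambda$ and $\|\nabla\ddot u\|_2\lesssim b^2/\lambda$. The first term is therefore $O(b^2/\lambda^2)$. We have $V=w+O(a)$, $\bar p=1+O(a)$ and $\int w\cdot\nabla\ddot u=0$, so the second term is $O(ab^2/\lambda)$.

In (6), the matrices $A$, $J$ and $D\bar T$ all equal $I+O(a)$. Hence $\operatorname{div}\{A\nabla(\dot u-f+g\circ\bar T)\}$ is the divergence of a field of size $O(ab/\lambda)$. By (5), $\nabla\dot u=\nabla(f-g\circ\bar T)+O(ab/\lambda)$ in $L_2$. Finally, integration by parts and $\operatorname{div}w=0$ give
$$\int\Delta f\;w\cdot\nabla f=-\int\nabla f\cdot(Dw)\nabla f=O(b^2/\lambda^2).\qquad∎$$

For both constructions, divide $\mathbb T$ into $k^d$ cubes with centers $x_c$. On cube $c$, use the local coordinate $y=k(x-x_c)\in(-1/2,1/2)^d$, and put $\varsigma_c=1$ if $w_1(x_c)\ge0$ and $\varsigma_c=-1$ otherwise. All bump functions are smooth, nonzero and compactly supported in the open cube. The constant $c_0>0$ is chosen small enough that all pairs below lie in $\mathcal P_s(L)$.

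**The exponent $\kappa_1$.** Let $F$ be a radial bump, let $\tau_c$ be independent uniform signs, and set $\lambda=k$ and $b=c_0k^{-s}$. On cube $c$, put
$$f=bk^{-2}\tau_cF(y),\qquad g=bk^{-2}\tau_c\varsigma_c\,\partial_1F(y).$$
Take $\bar\theta=(1,1)$, where $\psi$ and its EIF vanish. By radial symmetry, $\int\Delta F\,\nabla\partial_1F=d^{-1}\|\Delta F\|_2^2\,e_1$. Lemma S3 gives, for every choice of signs, as $k\to\infty$,
$$\psi(\bar\theta+h)=-\frac{b^2}{k}\Big\{d^{-1}\|\Delta F\|_2^2\,\|w_1\|_1+o(1)\Big\}.\tag{11}$$

Compare the mixture over signs with the law under $\bar\theta$. Let $\tau'$ be an independent copy of the signs. For a constant $C$ depending on $F$,
$$1+\chi^2\le\mathbb E\exp\Big(Cnb^2k^{-d}\sum_c\tau_c\tau_c'\Big)\le\exp(C^2n^2b^4k^{-d}).$$
With $k=\lceil n^{2/(4s+d)}\rceil$, the right side is at most $\exp(C^2c_0^4)$. For small $c_0$, the total variation is below $1/2$. The separation in (11) is of order $k^{-1-2s}\asymp n^{-\kappa_1}$.

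**The parametric bound.** For a fixed large $k$, (11) is negative at both $\bar\theta+h$ and $\bar\theta-h$, while $\psi(\bar\theta)=0$. So $\psi$ is not affine on this segment, and the same is true for the original $\eta$. The original functional thus has nonzero derivative at some interior point. Two points of the segment at distance a small multiple of $n^{-1/2}$ give the bound $n^{-1/2}$.

**The exponent $\kappa_2$.** We may assume $\kappa_2<1/2$, that is, $d>4s^2+4s+2$. Take $\varepsilon<2s/d$ small enough that $(1+\varepsilon)\kappa_2<1/2$, and set
$$k=\lceil n^{(1+\varepsilon)/(2s+d)}\rceil,\qquad a=c_0k^{-s},\qquad\lambda=k/a,\qquad b=c_0\lambda^{-s}.$$

For a large even $j$, define probability measures $\nu_0,\nu_1$ on $[0,1]$ by letting $\nu_0-\nu_1$ put mass $2^{1-j}(-1)^i\binom ji$ at $i/j$, for $0\le i\le j$. For smooth $\Psi$, there is $\xi\in[0,1]$ with
$$\int\Psi\,d(\nu_0-\nu_1)=2^{1-j}j^{-j}\Psi^{(j)}(\xi).\tag{12}$$
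In particular, the moments of order below $j$ agree, while the integrals of $\cos$ differ. Under prior $\iota\in\{0,1\}$, the $\tau_c$ are i.i.d. from $\nu_\iota$.

Choose a bump $U$ with $U(y)=y_1$ for $|y|\le1/4$, and a bump $\chi$ supported in $|y|\le1/8$. On cube $c$, put $\omega=\lambda(x-x_c)_1$ and
$$\bar u=ak^{-2}\tau_cU(y),\qquad\bar p=\det\{I+a\tau_c\nabla^2U(y)\},$$
$$f=b\lambda^{-2}\chi(y)\sin\omega,\qquad g=b\lambda^{-2}\varsigma_c\,\chi(y)\cos\omega .$$
By Proposition 2.1, $\bar T=\mathrm{id}+\nabla\bar u$ is the optimal map for $\bar\theta=(\bar p,1)$. The data come from $\bar\theta+(\Delta f,\Delta g)$. We evaluate the three terms of Lemma S3 on the scale
$$\Delta_n=b^2/\lambda\asymp k^{-(1+s)(1+2s)}.$$

*Quadratic term.* On the support of $\chi$, the map $\bar T$ is translation by $\tau_ce_1/\lambda$. Since $k/\lambda=a$, there we have
$$\Delta f=-b\chi\sin\omega+O(ab),\qquad\nabla(g\circ\bar T)=-\frac b\lambda\,\varsigma_c\chi\sin(\omega+\tau_c)\,e_1+O(ab/\lambda).$$
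Use $2\sin\omega\sin(\omega+\tau_c)=\cos\tau_c-\cos(2\omega+\tau_c)$ and integrate the oscillating part by parts. The quadratic term equals
$$-\frac{\Delta_n}{2}\Big\{\|\chi\|_2^2\,k^{-d}\sum_c|w_1(x_c)|\cos\tau_c+o(1)\Big\}.$$
After division by $\Delta_n$, this converges in probability to different constants under the two priors.

*Linear term.* The pair $\bar\theta$ is regular at scale $k$. By Lemma S1, $\|\nabla^l\phi_{\bar\theta}\|_2\lesssim k^l$ for every $l\ge1$. Integrating by parts repeatedly in $x_1$ gives $|\langle\phi_{\bar\theta},h\rangle|\lesssim b(k/\lambda)^l=ba^l$ for every $l$. This is $o(\Delta_n)$.

*Constant term.* We have $\psi(\bar\theta)=\sum_c\Psi_c(a\tau_c)$, where
$$\Psi_c(t)=\int_{\text{cube }c}\eta\big(x,x+tk^{-1}\nabla U(y)\big)\det\{I+t\nabla^2U(y)\}\,dx .$$
Since $|\Psi_c^{(j)}|\lesssim k^{-d}$, (12) shows that the two prior means differ by $O(a^j)$. This is $o(\Delta_n)$ for large $j$.

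The field $w$ integrates to zero against $\nabla U(y)$ on each cube, so $|\Psi_c(t)|\lesssim k^{-d-1}t^2$. The prior standard deviations are therefore $O(k^{-d/2-1-2s})$. This is $o(\Delta_n)$ because $d/2>s(1+2s)$.

Thus $\psi$ concentrates at two values whose distance is of order $\Delta_n$.

*Total variation.* The second sample has the same law under both priors. Every cube has mass $k^{-d}$ under $\bar p+\Delta f$, whatever the $\tau_c$. Conditionally on which observations fall in which cube, both mixtures are therefore products over cubes.

In a cube containing $m$ observations, the likelihood relative to the uniform law is the polynomial
$$\ell(t)=\prod_{i=1}^m\big[\det\{I+t\nabla^2U(y_i)\}+\Delta f(x_i)\big],$$
evaluated at $t=a\tau_c$. Put $R=(k^d/n)^{1/2}$. For large $n$ we have $b\le a\le R\le1$ and $a/R\le n^{-\varepsilon/2}$.

For complex $t$ with $|t|=R$, each factor has mean one under the uniform law and lies within $CR$ of one. By the Cauchy–Schwarz inequality, $\|\ell(t)\|_{L_1}\le e^{CmR^2}$. Cauchy's formula then bounds the $L_1$ norm of the coefficient of $t^l$ by $R^{-l}e^{CmR^2}$. The moments of order below $j$ agree, so the two mixtures in this cube differ in $L_1$ by $O(e^{CmR^2}(a/R)^j)$.

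Since $m$ is binomial with mean $R^{-2}$, we have $\mathbb Ee^{CmR^2}\lesssim1$. Summing over cubes bounds the total variation by $O(k^dn^{-j\varepsilon/2})$, which tends to zero for large $j$.

The minimax risk is therefore $\gtrsim\Delta_n\asymp n^{-(1+\varepsilon)\kappa_2}$. As $\varepsilon$ can be taken arbitrarily small, this proves Theorem 4.1(b). ∎
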